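\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tmix}{\tau_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Attach}{\textsc{Attach}}
\newcommand{\Match}{\textsc{Match}}
\newcommand{\Connect}{\textsc{Connect}}

\title{Parallel and Distributed Algorithms over One-Way Links\\ via Almost-Optimal Round-Trip Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a network of unknown topology can find almost optimal routes even if each link carries messages in one direction only. Suppose that given pairs of nodes in an arbitrary directed network can be joined by round trips with congestion $c$ and dilation $h$. Our algorithm finds round trips with congestion $c\cdot n^{o(1)}$ and dilation $h\cdot n^{o(1)}$. It takes $\poly(c+h)\cdot n^{o(1)}$ rounds, uses $O(\log n)$-bit messages, and never sends anything against the direction of a link. The routing algorithms of Ghaffari and Li [DISC'18] for well-mixing networks, and of Haeupler, R\"acke and Ghaffari [STOC'22] for general networks, depend on two-way links. For one-way links, to our knowledge, no bound sublinear in the number of pairs was known, even on random networks.

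Two general transformations follow. First, after a setup phase, every CONGEST algorithm can be run on every strongly connected one-way network, with a slowdown within $n^{o(1)}$ of the best that packet forwarding achieves when the topology is known. Second, a work-efficient PRAM algorithm with $T$ steps can be run in $T\cdot n^{o(1)}$ rounds on every bounded-degree directed expander, and in $T\cdot\tmix\cdot n^{o(1)}$ rounds on every Eulerian one-way network.

The algorithm replaces the missing feedback by a parallel computer that it grows inside the network from a single node. Each version of this computer supplies the feedback needed to wire the next, larger one.
\end{abstract}

\section{Introduction and Related Work}

This paper shows that a network does not need two-way links in order to discover good routes, or to run parallel algorithms along them.

Ghaffari and Li~\cite{GL}, building on Ghaffari, Kuhn and Su~\cite{GKS}, gave a general way to run PRAM algorithms in a message-passing network, at a cost of $\tmix\cdot2^{O(\sqrt{\log n})}$ rounds per step. Behind their result is a question that has since become central to the area~\cite{HWZ}: how much does a network lose by not knowing its own topology? Haeupler, R\"acke and Ghaffari~\cite{HRG} addressed it for all undirected networks. They construct routes that are optimal up to a factor $n^{o(1)}$, and they take $n^{o(1)}$ rounds whenever the optimum is $n^{o(1)}$.

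All these algorithms explore the network and then report back along the reversed path. This is impossible when links are one-way, as they are with unequal radio ranges or failed ports. Consider the most basic task in that setting: to tell every node who is at the far end of each of its links. The best method we are aware of floods all the answers through the whole network, which takes a linear number of rounds even on a sparse random digraph. We bring this down to $n^{o(1)}$ rounds on every network in which the answers can be forwarded that fast.

We begin with the two models.

\paragraph{The Distributed Model: One-Way CONGEST.}
The network is a directed multigraph $G$ with $n$ nodes and $m\le\poly(n)$ links. In each synchronous round, a link $(u,v)$ carries one word of $O(\log n)$ bits from $u$ to $v$, and nothing from $v$ to $u$. Nodes have unique identifiers, port numbers, private randomness and unbounded local computation. They know $n$ and the numerical parameters of the theorem in question, such as $c$ and $h$ below. They know nothing else about $G$. The usual CONGEST model is the special case in which links come in opposite pairs. Most work on directed graph problems in CONGEST stays in that special case, with the directions being only part of the input.

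\paragraph{The Parallel Model: PRAM.}
Synchronous processors share a memory of words. Concurrent reads and writes are allowed, and an arbitrary one of several conflicting writes succeeds.

\paragraph{What Goes Wrong Without Feedback?}
A breadth-first search tells each node its parent, but tells no node its children. News about the far end of a link reaches the near end only around a directed cycle. Finding many such cycles without congestion is the routing problem itself.

This circularity can be fatal. In Appendix~\ref{app:lower} we give a network of constant diameter and a set of packets that can be delivered in one round if the topology is known, but need $\Omega(n/\log n)$ rounds otherwise. In that example there is ample capacity from the sources to the destinations, and almost none back.

\paragraph{What Remains Possible?}
The natural assumption is therefore that good routes exist in both directions, although the two directions may use different links. We prove that this assumption is enough. We need no bound on degrees, diameter, expansion or mixing time.

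\subsection{Our Results}

Throughout, $F$ stands for a quantity of the form
\[
F=2^{O(\sqrt{\log n\log\log n})}=n^{o(1)},
\]
not necessarily the same at each occurrence. All algorithms succeed with high probability (w.h.p.), that is, with probability $1-n^{-C}$ for any prescribed constant $C$.

\subsubsection{Round-Trip Routing on Arbitrary Networks}

A \textbf{request} is a pair of nodes that share a name for it. A \textbf{round trip} for the request is a closed directed walk through both nodes. The \textbf{dilation} of a family of walks is the largest number of links in one walk. Its \textbf{congestion} is the largest total number of traversals of one link.

\begin{theorem}\label{thm:main}
Suppose that a set of requests in a one-way network has round trips with congestion at most $c$ and dilation at most $h$. Then round trips with congestion $c\cdot F$ and dilation $h\cdot F$ can be computed in $(c+h)^{O(1)}\cdot F$ rounds.
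\end{theorem}

\paragraph{Ideas of the Proof.}
A \emph{machine} is a hypercube embedded in the network, on which we can run parallel algorithms. A single node is a machine. The proof enlarges machines by means of three ideas.

The first is that a machine can find paths by forward messages alone, provided that the paths start and end in it. Each node picks a random predecessor, and the machine reads off the paths that arrive at it. It selects some of them and passes them, internally, back to their starting points. In this way it can attach new nodes and wire a larger machine. The new wires are fresh paths in the network, so the loss in quality does not compound.

The second idea handles bottlenecks. When a search for paths fails, it yields a cheap way to lengthen links that pushes many pairs of nodes apart. Our machines grow along nested random samples. A counting argument shows that a bottleneck for the sample is then also a bottleneck for the nodes that the machine has never heard of.

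The third idea is a local measure of progress. A node cannot tell whether it lies in a well-connected region or merely downstream of one. We show that the set of nodes shortly upstream of it keeps shrinking or spreading apart in either case. Meanwhile few requests are harmed.

\subsubsection{Transformations}

For a strongly connected network $G$, let $\rho(G)$ be the least $\rho$ such that one can choose, for every link $(u,v)$, a walk from $v$ to $u$, with congestion and dilation at most $\rho$. Forwarding one packet backward across every link takes at least $\rho(G)$ rounds, even with full knowledge of $G$.

\begin{theorem}[Two-way to one-way]\label{thm:twoway}
Let $\rho\ge\rho(G)$. After $\rho^{O(1)}\cdot F$ rounds of setup, each round of ordinary CONGEST on the underlying undirected graph of $G$ can be simulated in $\rho\cdot F$ one-way rounds.
\end{theorem}

Let $R(G)$ be the least $R$ such that, for every permutation $\pi$ of the links, there are walks from the head of each link $e$ to the tail of $\pi(e)$ with congestion and dilation at most $R$. Some permutation takes $R(G)$ rounds to forward, even when $G$ is known. For bounded-degree directed expanders, $R(G)$ is polylogarithmic~\cite{LR}.

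\begin{theorem}[Parallel to one-way]\label{thm:pram}
Let $G$ be strongly connected. A PRAM algorithm with $T$ steps and at most $Mm\le\poly(n)$ processors and memory cells can be simulated on $G$
\begin{enumerate}
\item[(a)] in $(R^{O(1)}+TMR)\cdot F$ rounds, where $R\ge R(G)$;
\item[(b)] in $TM\cdot\tmix\cdot F$ rounds, if $G$ is Eulerian and has mixing time $\tmix$.
\end{enumerate}
\end{theorem}

Part (b) is the transformation of~\cite{GL} without two-way links, at the price of a slightly larger subpolynomial factor.

\paragraph{Applications.}
Known parallel algorithms now carry over.

\begin{corollary}\label{cor:apps}
The following problems take $R(G)^{O(1)}\cdot F$ rounds on a strongly connected one-way network, and $\tmix\cdot F$ rounds on an Eulerian one:
\begin{itemize}
\item delivering packets addressed by identifier, if each node sends and receives at most as many packets as it has links;
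\item minimum spanning tree, and $(1\pm\eta)$-approximate single-source shortest paths, transshipment and maximum flow, for constant $\eta>0$, on the underlying undirected graph with polynomially bounded weights.
\end{itemize}
\end{corollary}

\subsection{Other Related Work}

One-way networks are a classical topic. Afek and Gafni~\cite{AG} studied traversal and election in them. Even, Litman and Winkler~\cite{ELW}, and Ostrovsky and Wilkerson~\cite{OW}, studied directed networks of automata, including the problem of sending a message backward across a link. Kuhn and Oshman~\cite{KO} proved polynomial lower bounds for data aggregation in worst-case directed networks of diameter two.

With two-way links, expander routing has been made deterministic~\cite{CS,CHS}. Cycle covers of low congestion are studied in~\cite{PY}, and length-constrained flows in~\cite{HHS}. In the centralized setting, routing on directed expanders appears in~\cite{JLSW}, and directed length-constrained expander decompositions in~\cite{HLSW}.

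Our proof uses several known tools. These are the two-hop pairing of random edges from~\cite{GL}, the cut-matching game~\cite{KRV} in its directed form~\cite{Louis}, and clustering by random shifts~\cite{MPX}, which was applied to digraphs in~\cite{PRSTV}. We also use multiplicative prices~\cite{GK} and length increases in place of cuts~\cite{HWZ,HRG}. Sampling paths by counting them goes back to~\cite{LPP,HHS}, where tokens travel backward. Our forward version is analyzed by exposing a random forest one path at a time, as in Wilson's algorithm~\cite{Wilson}.

\section{Round-Trip Routing}\label{sec:routing}

\begin{definition}
An instance consists of at most $\poly(n)$ requests with distinct $O(\log n)$-bit names. A request has two distinct end nodes. Each end knows the name, and knows whether it is the first or the second end. A solution consists of a round trip for each request. For each visit of a round trip to a node, that node must know the name, the position on the walk and the next link.
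\end{definition}

We use two standard facts. The first follows from random delays and moves packets only forward.

\begin{fact}[\cite{LMR}]\label{fact:delay}
Given a solution with congestion $c$ and dilation $h$, the two ends of every request can exchange a word in $(c+h)\cdot\poly(\log n)$ rounds. The schedule can be reused.
\end{fact}

\begin{fact}[\cite{Leighton}, Chapter 3]\label{fact:cube}
By sorting, a hypercube with $P$ nodes simulates one step of a PRAM with $MP$ processors and cells in $M\cdot\poly(\log (2MP))$ rounds. Every permutation of its nodes has paths with congestion and dilation $O(\log P)$.
\end{fact}

\subsection{The Setting}

\paragraph{Passing to local broadcast.}
We work in a digraph $H$. It has one vertex for each link of $G$, and one vertex, called a \textbf{terminal}, for each end of each request. A link starts at its tail and ends at its head. A terminal starts and ends at its own node. There is an arc $x\to x'$ whenever $x\ne x'$ and $x$ ends where $x'$ starts.

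Each vertex is simulated by the node at which it starts. One round of $G$ then lets every vertex of $H$ send one word, the same word, to all its out-neighbors. Messages carry the identifier of the sender, so a vertex knows its incoming arcs.

In $H$, congestion means the number of visits to a \emph{vertex}. The promised round trips give, for each request, a closed walk in $H$ through both its terminals. We call these the \textbf{reference walks}. They have congestion at most $c$ and, after we increase $h$ by $2$, at most $h$ arcs each. They appear only in the analysis. Conversely, erasing the terminals from walks in $H$ gives walks in $G$ with no larger congestion or dilation. So it suffices to solve the problem in $H$. The two terminals of a request are called \textbf{partners}.

\paragraph{Conventions.}
In this section, $n$ is a known upper bound on $|V(H)|$ and $\lambda=\lceil\log_2n\rceil$. This changes $n$ only polynomially. A reference walk can be shortened to two simple paths, so we assume $c,h\le2n$. We let $A$ be a sufficiently large integer constant, and assume that $n$ is large in terms of $A$.

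A quantity is \textbf{small} if it is at most $(c+h)^{O(1)}F$. Every subroutine gets a fixed small number of rounds, so all vertices follow a common schedule. The subroutines succeed w.h.p.\ and are invoked $\poly(n)$ times. We therefore disregard their failures.

\paragraph{Lengths, prices and cells.}
Each arc has an integer length $\ell\ge1$ and may be \emph{deleted}. Both are recorded at its head. We write $d(a,b)$ for the distance from $a$ to $b$ along undeleted arcs.

A \textbf{price vector} $y$ assigns a nonnegative integer to each vertex. It defines the lengths
\[
\ell_y(u,v)=\ell(u,v)+y(u)+y(v),
\]
with distances $d_y$. For a walk $P$, let $y(P)$ be the sum of the prices over its visits. Then $\ell_y(P)\le\ell(P)+2y(P)$.

The algorithm partitions the vertices into \textbf{cells} and deletes all arcs between cells. The subroutines run inside one cell, so all cells can run them at once.

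\begin{definition}
A \textbf{machine} consists of a nonempty set $U$ of vertices, called \textbf{hubs}, and a hypercube of which each hub hosts one or two nodes. For each ordered pair of adjacent cube nodes there is a walk between their hosts, known in full to the first host.

An \textbf{ear} for a vertex $x$ is a walk from a hub through $x$ to a hub. The machine \textbf{controls} a set $W\supseteq U$ if it stores an ear for each $x\in W\setminus U$, and $x$ knows this ear too. The cube walks and the ears must have small congestion and dilation.
\end{definition}

A packet can carry its entire route in its header. Hence a small number of words can be sent along each of these walks in a small number of rounds. Every ear visits a hub, so $|W|/|U|$ is small. By Fact~\ref{fact:cube}, a machine can therefore do each of the following in a small number of rounds:
\begin{itemize}
\item exchange a small number of words with every vertex of $W$;
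\item run a PRAM algorithm for a small number of steps, with a small number of processors and cells per vertex of $W$.
\end{itemize}
The computations that we give to machines consist of sorting, prefix sums, arithmetic and following pointers for a small number of steps. They are all of this kind.

\subsection{Finding Paths by Forward Messages}

\begin{lemma}\label{lem:paths}
Let a machine with hubs $U$ control $W$, and let $L\le n^2$ and $\Gamma$ be small positive integers. There are two procedures, each taking a small number of rounds. Each finds some number $k$ of walks, of length at most $L$ and congestion $O(\Gamma\lambda)$. Each also returns a price vector $y$ with $\|y\|_1\le2Lk/\Gamma$, of which every vertex knows its own entry.
\begin{enumerate}
\item $\Attach(Z;L,\Gamma)$ takes a set $Z$ disjoint from $U$. The members of $Z$ know that they belong to it, but the machine need not. The walks are ears for $k$ distinct members of $Z$. Every other $x\in Z$ satisfies
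\[
d_y(a,x)+d_y(x,b)>L\qquad\text{for all }a,b\in U.
\]
\item $\Match(X,Y;L,\Gamma)$ takes disjoint sets $X,Y\subseteq W$ of equal size. The walks lead from $k$ distinct members of $X$ to $k$ distinct members of $Y$. All unmatched $a\in X$ and $b\in Y$ satisfy $d_y(a,b)>L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both procedures accept source--sink paths in an auxiliary graph.

For \Match, this graph is the cell, with sources $X$ and sinks $Y$. When a path is accepted, its ends cease to be a source and a sink.

For \Attach, it consists of two copies of the cell. Each $x\in Z$ has a \emph{gate}, which is an arc of length $0$ from its first copy to its second. The sources are the first copies of the hubs, and the sinks are their second copies. A source--sink path is thus an ear. When it is accepted, its gate is removed.

In both cases, every vertex of a source--sink path is incident to an arc of that path which is not a gate.

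\paragraph{Phases.}
There are $\Gamma$ phases. A phase starts with price $0$ on every auxiliary vertex. Prices lengthen all arcs except gates, as described above. The phase accepts paths of current length at most $L$ until none is left. On accepting a path, it replaces the price $y(v)$ by $2y(v)+1$ at each vertex $v$ of the path.

One acceptance raises the total price by $\sum_v(y(v)+1)\le2L$. A vertex of price above $L$ is not used again in the phase, so each vertex lies on $O(\lambda)$ accepted paths per phase.

Some phase accepts at most $k/\Gamma$ paths. We return its final prices, adding up the prices of the two copies in the case of \Attach. The machine announces this choice along the paths of that phase. Every source, sink and gate that is left at the end was present at the end of that phase. This gives the distance bounds. It remains to implement a phase.

\paragraph{One iteration of a phase.}
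Let $D(v)$ be the current distance from the set of sources to $v$, and let $\nu(v)$ be the number of paths that attain it. We consider only vertices with $D(v)\le L$, and we call such a sink \emph{live}. The arcs on shortest paths form an acyclic graph. We have $\nu(v)\le(2n+1)^{L+2}$, so a forward computation finds all values $D(v)$ and $\nu(v)$ in $O(L^2)$ rounds.

Each vertex $v$ that is not a source now picks, independently, one predecessor $u$ in this acyclic graph, with probability $\nu(u)/\nu(v)$. These choices form a forest rooted at the sources. The forest path $P_t$ to a live sink $t$ is uniform among the shortest paths to $t$. By passing lists forward, $t$ learns $P_t$ in $O(L^2)$ rounds, and it gives $P_t$ to the machine.

The machine draws $j\in\{0,\dots,\lambda\}$ uniformly and marks each live sink independently with probability $2^{-j}$. It accepts $P_t$ if $t$ is the only marked sink with its root. The accepted paths are vertex-disjoint. The machine hands each of them to its source. The source sends a packet along it, which updates the prices and informs the gate.

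\paragraph{Progress.}
Fix a live sink $t$. Let $P'$ be a uniform shortest path to $t$, independent of everything else. We claim that
\begin{equation}\label{eq:hit}
\Pr[P'\text{ meets an accepted path}]\ \ge\ \gamma:=\frac1{6(\lambda+1)}.
\end{equation}
Expose the marks and the forest paths of all marked sinks. Let $\Phi$ be the union of these paths. This determines the accepted paths, and it leaves the choices of all vertices outside $\Phi$ unexposed. So $P'$ and $P_t$, traced backward from $t$ until they first enter $\Phi$, have the same distribution.

If the tree of $t$ has exactly one marked sink, then $P_t$ enters $\Phi$, and does so on an accepted path. The probability in \eqref{eq:hit} is therefore at least the probability of this event. Now condition on the forest instead, and let the tree of $t$ contain $s\ge1$ live sinks. With probability $1/(\lambda+1)$ we have $1/(2s)<2^{-j}\le1/s$. In that case exactly one of these sinks is marked with probability at least $1/(2e)$. This proves \eqref{eq:hit}.

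A path that meets an accepted path becomes longer or disappears, and no path becomes shorter. By \eqref{eq:hit}, with probability at least $\gamma/2$, at least a $\gamma/2$ fraction of the shortest paths to $t$ meet an accepted path. Then $t$ ceases to be live, or $D(t)$ grows, or $\nu(t)$ is multiplied by at most $1-\gamma/2$. Since $\log\nu(t)=O(L\lambda)$, the sink $t$ survives at most $O(L^2\lambda/\gamma)$ such events. After $O(L^2\lambda^3)$ iterations, w.h.p.\ no sink is live.
\end{proof}

\subsection{From Paths to Machines}

\Match\ does not let us choose who is matched to whom. We obtain prescribed pairs in two steps. The first is the directed cut-matching game~\cite{KRV,Louis}, proved in Appendix~\ref{app:mix} in the form that we need.

For permutations $\pi_1,\dots,\pi_\mu$ of a set $W$, a \textbf{lazy walk} has $\mu$ steps. In step $t$ it moves from $x$ to $\pi_t(x)$ with probability $1/2$, and otherwise it stays at $x$.

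\begin{lemma}\label{lem:mix}
Let $|W|\le n$ and $\mu=A\lambda^2$. Consider $\mu$ rounds of the following game. In round $t$, a machine that controls $W$ names disjoint sets $X,Y\subseteq W$ of size $\lfloor|W|/2\rfloor$. It then receives an arbitrary permutation $\pi_t$ of $W$ with $\pi_t(X)=Y$ and $\pi_t(Y)=X$. The machine can play so that, w.h.p., a lazy walk from any starting point ends within total variation distance $n^{-\Omega(A)}$ of uniform.
\end{lemma}

The second step is a directed version of the hierarchy of Ghaffari and Li~\cite{GL}. Put
\[
g=\lceil\sqrt\lambda\,\rceil,\qquad \Delta=A\lambda^28^g=2^{O(\sqrt{\log n})}.
\]
Call a list of ordered pairs \textbf{sparse} if each element occurs in it at most $4\lambda$ times.

\begin{lemma}\label{lem:pair}
Let $k\le n$, and fix a sparse list of pairs from $\{0,\dots,k-1\}$. Give each element $\Delta$ outgoing arcs with independent uniform heads. Then w.h.p.\ the pairs can be joined by walks of at most $\Delta$ arcs each, using no arc twice in total. A PRAM with $k\cdot\poly(\Delta)$ processors and cells finds them in $\poly(\Delta)$ steps.
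\end{lemma}

\begin{proof}
An \emph{$i$-class} is a nonempty residue class modulo $2^{gi}$. There is one $0$-class, and the $g$-classes are singletons. An $(i+1)$-class makes up a fraction $f\ge2^{-g-1}$ of its $i$-class.

We construct levels $i=0,\dots,g-1$. At level $i$, each element has $\Delta_i=\Delta/4^i\ge A\lambda^22^g$ arcs, whose heads are independent and uniform in its $i$-class. Level $0$ is given. Each element designates in advance a quarter of its level-$i$ arcs as \emph{opening}, a half as \emph{closing}, and a quarter as \emph{delivery} arcs.

Expose the heads of the opening arcs. For each closing arc, expose only the $(i+1)$-class of its head. Consider an element $w$ and an $(i+1)$-class $C$ that makes up a fraction $f$ of the $i$-class of $w$. The number of opening arcs from $C$ to $w$ has mean $f\Delta_i/4$. The number of closing arcs from $w$ to $C$ has mean $f\Delta_i/2$. By Chernoff bounds, w.h.p.\ every such opening arc can be given its own such closing arc. These two-arc walks are the arcs of level $i+1$. Given what was exposed, their heads are independent and uniform in the required classes.

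We now move one packet for each pair. Before level $i$, each packet lies in the $i$-class of its target, and each element holds at most $\lambda^2$ packets. W.h.p., each element has at least $\lambda^2$ delivery arcs into each $(i+1)$-class inside its $i$-class. Looking only at the classes of the heads, we give each packet its own delivery arc into the $(i+1)$-class of its target. The packets then land independently and uniformly in those classes. A class $C$ receives at most $4\lambda|C|$ packets, so the bound on the loads persists w.h.p.

After $g$ levels, all packets have arrived. Each has used $\sum_{i<g}2^i\le\Delta$ original arcs. Every arc of every level is used at most once, either by a packet or as half of an arc of the next level. All the assignments can be made by sorting.
\end{proof}

\begin{lemma}\label{lem:connect}
Let a machine control $W$, and let $L,\Gamma$ be as in Lemma~\ref{lem:paths}. Given a sparse list of pairs from $W$, a procedure $\Connect(W;L,\Gamma)$ finds walks for some of the pairs. It takes a small number of rounds and makes $2\mu$ calls to \Match\ with parameters $L,\Gamma$. The walks have dilation at most $\mu\Delta L$ and congestion $O(\mu\Delta\Gamma\lambda)$. If each call leaves at most $f$ sources unmatched, then at most $2\mu\Delta f$ pairs get no walk.
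\end{lemma}

\begin{proof}
Play the game of Lemma~\ref{lem:mix}. In round $t$, call \Match\ from $X$ to $Y$ and from $Y$ to $X$. Complete the two partial matchings arbitrarily to a permutation $\pi_t$ as the game requires. Call the added moves between $X$ and $Y$ \emph{fake}.

In its memory, the machine samples $\Delta$ lazy walks from each member of $W$. W.h.p., their ends can be coupled with independent uniform ends. We apply Lemma~\ref{lem:pair} with these lazy walks as the arcs.

Each lazy step is doubly stochastic. So a given move $x\to\pi_t(x)$ of round $t$ is used by $\Delta/2$ lazy walks in expectation, and by at most $\Delta$ w.h.p. Discard each pair whose route uses a fake move. There are at most $2\mu f$ fake moves, so at most $2\mu\Delta f$ pairs are discarded. In the other routes, replace each move by the path that \Match\ found for it. The bounds follow from Lemma~\ref{lem:paths}.
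\end{proof}

\begin{lemma}\label{lem:rebuild}
With one call to $\Connect(W;L,\Gamma)$ and a small number of further rounds, a machine that controls $W$ can find a set $U'\subseteq W$ and, if $U'$ is nonempty, build a machine with hubs $U'$. The new machine has dilation $O(\mu\Delta L\lambda)$ and congestion $O(\mu\Delta\Gamma\lambda^2)$. If each call to \Match\ leaves at most $f$ sources unmatched, then $|W\setminus U'|\le6\mu\Delta f$.
\end{lemma}

\begin{proof}
Place a hypercube on $W$, with one or two nodes per member. Its ordered adjacent pairs form a sparse list, to which we apply \Connect. Call a cube edge \emph{faulty} if one of its two directions gets no walk. At most $2\mu\Delta f$ edges are faulty.

For cube nodes $x$ and $w$, let $P(x,w)$ be the path that corrects the bits in order. Call $x$ \emph{good} if $P(x,w)$ has no faulty edge for at least two thirds of all $w$. These counts can be computed one dimension at a time. For every cube edge $e$ and uniform $w$,
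\begin{equation}\label{eq:cube}
\sum_x\Pr_w[e\in P(x,w)]=1.
\end{equation}
Hence at most $6\mu\Delta f$ nodes are not good. Let $U'$ consist of the hosts of good nodes, and represent each host by one good node.

Place a new hypercube on $U'$. We route its edges through random intermediate nodes, as in~\cite{VB}. To join representatives $x$ and $x'$, choose $w$ uniformly among the nodes for which neither $P(x,w)$ nor $P(x',w)$ has a faulty edge. At least a third of all nodes qualify, so $O(\lambda)$ trials suffice. Use $P(x,w)$ followed by the reverse of $P(x',w)$. By \eqref{eq:cube}, each old cube edge is used at most $12\lambda$ times in expectation, and $O(\lambda)$ times w.h.p. Finally, the old machine sends each new hub its walks.
\end{proof}

The bounds on the new machine do not depend on the old machine or on the ears. This is why the construction can be repeated.

\subsection{The Algorithm}

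We fix the following parameters, in this order:
\begin{gather*}
q=\Big\lceil\sqrt{\lambda/\log_2\lambda}\,\Big\rceil,\qquad K=\lceil n^{1/q}\rceil,\qquad
\alpha=\frac1{33AK\lambda},\qquad \eps=\frac{\alpha}{16\mu\Delta},\qquad \delta=\frac{\eps^2}4,\\
J=AKq\lambda/\delta,\qquad Q=Jq(\lambda+1),\qquad r_i=AhQ\lambda\,(32\lambda)^i\quad(0\le i\le q),\\
\Gamma_0=32cQ\mu\lambda\,r_q/h,\qquad \Gamma_1=A\Gamma_0r_q\lambda/\eps,\qquad \Gamma_2=AQ\lambda\Gamma_1.
\end{gather*}
The quantities $K$, $1/\eps$, $Q$, $r_q/h$ and $\Gamma_0/c$ are all at most $F$. In particular $r_q\le n^2$, and $\Gamma_1$ and $\Gamma_2$ are small.

The algorithm runs $O(\lambda)$ \textbf{epochs}. An epoch begins by restoring all arcs with length $1$, and by making the terminals of all unserved requests \textbf{active}. It then performs $J$ \textbf{sweeps}. A sweep has one \textbf{step} for each pair $(i,p)$ with $0\le i<q$ and $p\in\{1,1/2,\dots,2^{-\lambda}\}$. An epoch thus has $Q$ steps. The step $(i,p)$ works as follows, where $r=r_i$.

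\begin{enumerate}
\item \textbf{Form cells.} Each active terminal becomes a \emph{seed} with probability $p$. A seed $o$ picks an \emph{offset} uniformly from $\{r,4r\}$. It also picks an integer $\xi\ge0$ with $\Pr[\xi\ge t]=(1-\beta)^t$, where $\beta=10\lambda/r$. Its \emph{radius} is the offset plus $\min(\xi,r)$.

The \emph{value} of $o$ at a vertex $v$ is its radius minus $d(o,v)$. The vertex $v$ takes as its label the seed of largest value, with ties broken by identifier. If no value is nonnegative, its label is $\bot$. The labels are found in $O(r)$ rounds, with each vertex forwarding its current best seed and value.

The label classes are the cells, and all arcs between cells are deleted. The cell $\bot$ stays idle. Every other nonempty cell contains its seed, by the triangle inequality.

\item \textbf{Grow a machine.} In the cell of $o$, the active terminals draw nested samples $S_0\subseteq\dots\subseteq S_\lambda$. Each lies in $S_j$ with probability $2^{j-\lambda}$, independently of the others, except that $o$ lies in all of them. Start from the machine with hubs $U_0=\{o\}$. For $j=1,\dots,\lambda$:
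\begin{enumerate}
\item Call $\Attach(S_j\setminus U_{j-1};8r,\Gamma_1)$. Let $W_j$ consist of $U_{j-1}$ and the terminals that got an ear. The machine now controls $W_j$.
\item If $j<\lambda$, apply Lemma~\ref{lem:rebuild} to $W_j$ with $L=r_{i+1}$ and $\Gamma=\Gamma_1$. Switch to the new machine, with hubs $U_j\subseteq W_j$. If $U_j$ is empty, the cell skips to item 4.
\end{enumerate}
The calls in iteration $j$ have \emph{level} $j$.

\item \textbf{Serve and drop.} Call $\Attach(S_\lambda\setminus W_\lambda;16r,\Gamma_2)$. Let $W^*$ consist of $W_\lambda$ and the terminals that got an ear. Call $\Connect(W^*;r_{i+1},\Gamma_0)$ on all ordered pairs of partners in $W^*$. These calls have level $\lambda$.

A request that gets both its walks is \textbf{served}, and its terminals become inactive. A terminal of $W_\lambda$ whose partner is not in $W^*$ is \textbf{dropped}, which makes it inactive for the rest of the epoch.

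\item \textbf{Lengthen.} Let $y$ be the sum of the price vectors returned by all calls in this step. Replace $\ell$ by $\ell_y$ on all arcs, including deleted ones.
\end{enumerate}

\subsection{Analysis}

We show that few requests lose a terminal by dropping, and that no terminal stays active until the end of an epoch. It follows that most requests are served.

\begin{lemma}\label{lem:loss}
Suppose that an epoch starts with $N$ unserved requests. The expected number of them that have a terminal dropped is at most $N/4$.
\end{lemma}

\begin{proof}
Let $C_1,\dots,C_N$ be their reference walks.

\paragraph{The reference walks stay short on average.}
A cell makes at most $4\mu\lambda$ calls to \Attach\ and \Match\ in a step. Each call has $L\le r_q$ and $\Gamma\ge\Gamma_0$, and it finds at most one walk per active terminal of the cell. So the total price returned during the epoch is at most $Q\cdot4\mu\lambda\cdot2r_q\cdot2N/\Gamma_0=hN/(2c)$. One unit of price adds at most $2c$ to the total length of the reference walks. Therefore, at all times,
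\begin{equation}\label{eq:short}
\sum_{k}\ell(C_k)\le2hN.
\end{equation}

\paragraph{Few reference walks break.}
Call a walk \emph{broken} once one of its arcs is deleted. Let $C$ be an unbroken closed walk of length $\Lambda$ at the start of a step, and fix a vertex $v$ on it. The value of a seed at any vertex of $C$ is within $\Lambda$ of its value at $v$. Fix the seeds and their offsets. Ignore the truncation of the numbers $\xi$ for now. It matters with probability at most $ne^{-10\lambda}\le\beta$.

If all values at $v$ are below $-2\Lambda$, then all of $C$ has label $\bot$. Otherwise, let $E_o$ be the event that $o$ is the best seed at $v$ and has value at least $-2\Lambda$ there. These events are disjoint. Given the choices of the other seeds, $E_o$ has the form $\xi\ge t$ for some $t\ge0$. If $\xi>t+4\Lambda$, then the value of $o$ at $v$ exceeds $2\Lambda$, and it exceeds every other value by more than $4\Lambda$. In that case all of $C$ has label $o$. Since $\xi$ is memoryless, $\Pr[\xi\le t+4\Lambda\mid \xi\ge t]\le\beta(4\Lambda+1)$.

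So $C$ breaks in this step with probability at most $6\beta\Lambda\le60\lambda\Lambda/r_0$. By \eqref{eq:short}, the expected number of reference walks that break in the epoch is at most $120Q\lambda hN/r_0\le N/8$.

\paragraph{Few other requests are dropped.}
Fix a step. Consider a request that loses its first terminal $x$ in this step, and whose reference walk $C$ is unbroken at that time. The partner $x'$ is active and lies in the same cell, so $x'\in S_\lambda\setminus W^*$. The terminal $x$ lies in $W_\lambda$, so it has an ear $P_x$ of length at most $8r$. If $x$ is a hub, we take the trivial ear, which no price lengthens, and read $y(P_x)$ as $0$.

Inserting $C$ into $P_x$ gives an ear for $x'$. Let $y$ be the price vector of the call to \Attach\ in item 3. By Lemma~\ref{lem:paths}, this ear has $\ell_y$-length more than $16r$. Hence
\[
\ell(C)+2y(C)+2y(P_x)>8r.
\]
Sum this over the $k$ such requests of the step, in all cells. The ears $P_x$ have congestion $O(\Gamma_1\lambda)$, and the reference walks have congestion $c\le\Gamma_1$. The vectors $y$ of all cells have total norm at most $64rN/\Gamma_2$. With \eqref{eq:short} we get
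\[
k\le\frac{hN}{4r_0}+O\Big(\frac{\Gamma_1\lambda N}{\Gamma_2}\Big)\le\frac N{8Q}.
\]
Over the $Q$ steps, this accounts for at most $N/8$ requests.
\end{proof}

We now define the measure of progress. For an active terminal $z$, let
\[
B_i(z)=\{\text{active terminals }a: d(a,z)\le r_i\}.
\]
For each $0\le i<q$, the terminal $z$ has three \textbf{counters}. The first is $|B_i(z)|$. The other two are the numbers of ordered pairs $(a,b)\in B_{i+1}(z)^2$ with $d(a,b)\le\theta$, for $\theta=4r_i$ and for $\theta=r_{i+1}$. While $z$ is active, its counters lie in $[1,n^2]$. They never increase within an epoch. The algorithm does not compute them.

\begin{lemma}\label{lem:progress}
Condition on any state at the start of a sweep in which $z$ is active. With probability at least $1/(700K)$, during the sweep either $z$ becomes inactive, or one of its counters is multiplied by at most $1-\delta$.
\end{lemma}

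\begin{proof}
Call either outcome a \emph{success}. Since $|B_0(z)|\ge1$ and $|B_q(z)|\le n$, some $i$ has $|B_{i+1}(z)|\le K|B_i(z)|$. Choose $p$ with $1/2<p|B_{i+1}(z)|\le1$, and consider the start of the step $(i,p)$. If $z$ is inactive by then, or $|B_i(z)|$ has halved, we already have a success.

Otherwise, condition on the state at this time. Write $r=r_i$, $B=B_i(z)$, $B^+=B_{i+1}(z)$ and $u=|B^+|$, and let $d$ denote the distances at this time. Then
\[
pu\le1,\qquad p|B|\ge\frac1{4K},\qquad u\le2K|B|.
\]
A given $o\in B$ is the only seed in $B^+$, and picks a given offset, with probability at least $p/(2e)$. These events are disjoint for different $o$. It therefore suffices to find at least $|B|/16$ choices of $o$, each with an offset, for which this event leads to success with probability at least $1/2$.

All radii are at most $5r$. So in this event, a vertex $v$ with $d(v,z)\le5r$ can only get the label $o$ or $\bot$.

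\paragraph{Case 1: at least $|B|^2/8$ pairs $(a,b)\in B^2$ have $d(a,b)>2r$.}
Then at least $|B|/16$ choices of $o$ have $d(o,b)>2r$ for at least $|B|/16$ members $b$ of $B$. With offset $r$, the radius of $o$ lies in $[r,2r]$. So $z$ joins the cell of $o$, and those members do not. They leave $B_i(z)$, which is a success.

\paragraph{Case 2: there are fewer such pairs.}
Then at least half of all $o\in B$ have $|I|\ge|B|/2$, where
\[
I=\{a\in B: d(o,a)\le2r\text{ and }d(a,o)\le2r\}.
\]
Fix such an $o$, with offset $4r$. Note that $o\in I$ and $|I|\ge u/(4K)$. Condition on the outcome of item 1, and let $d'$ denote the distances after it.

Let $a\in I$, and let $v$ lie on a shortest path from $o$ to $a$ or from $a$ to $o$. Then $d(o,v)\le4r$ and $d(v,z)\le5r$, so $v$ is in the cell of $o$. Hence $I$ lies in that cell, and
\begin{equation}\label{eq:inner}
d'(a,b)\le4r\qquad\text{for all }a,b\in I.
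\end{equation}
Ears have length at most $8r$ in item 2 and at most $16r$ in item 3. By induction, every member of a set $W_j$ or of $W^*$ has $d'$-distance at most $16\lambda r$ from $o$ and to $o$. So these sets lie in $B^+$, and
\begin{equation}\label{eq:outer}
d'(a,b)\le32\lambda r=r_{i+1}\qquad\text{for any two of their members }a,b.
\end{equation}

\emph{The sizes of the samples.} Put $\sigma_j=8\cdot2^{j-\lambda}u+A\lambda$. W.h.p., for all $j$,
\begin{equation}\label{eq:sample}
|S_j\cap B^+|\le\sigma_j,\qquad |S_j\cap I|\ge\alpha\sigma_j.
\end{equation}
The first bound is a Chernoff bound. For the second, put $x=2^{j-\lambda}|I|$, so that $\sigma_j\le32Kx+A\lambda$. If $x\ge A\lambda$, then w.h.p.\ $|S_j\cap I|\ge x/2\ge\alpha\sigma_j$. Otherwise $\alpha\sigma_j\le1$, and $o\in S_j\cap I$.

\emph{Obstacles in a sample give progress.} For a price vector $y$ and $\theta\in\{4r,r_{i+1}\}$, let
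\[
E(y,\theta)=\{(a,b)\in B^+\times B^+: d'(a,b)\le\theta<d'_y(a,b)\}.
\]
Suppose that some call returns $y$. Each pair in $E(y,\theta)$ is counted by the counter with threshold $\theta$ before the step, and is not counted after it. This counter is at most $u^2$. So we have a success if $|E(y,\theta)|\ge\delta u^2$.

We claim that the following holds w.h.p.\ for the vector $y$ of every call in the cell, where $j$ is the level of the call, and for both values of $\theta$:
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{if $|E(y,\theta)|<\delta u^2$, then there are no sets $X,Y\subseteq S_j$}\\
\text{with $|X|,|Y|\ge\eps\sigma_j$ and $X\times Y\subseteq E(y,\theta)$.}
\end{gathered}
\end{equation}
For $j=\lambda$ this is immediate, because $(\eps\sigma_\lambda)^2\ge\delta u^2$.

For $j<\lambda$, the vector $y$ depends on the sample, so we take a union bound. By \eqref{eq:sample}, the call finds at most $\sigma_j$ walks. Hence
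\[
\|y\|_1\le w:=\frac{2r_q\sigma_j}{\Gamma_1}\le\frac{2\eps\sigma_j}{A\lambda}.
\]
If $w<1$, then $y=0$ and $E(y,\theta)$ is empty. Otherwise $\eps\sigma_j\ge A\lambda/2$, and there are at most $(n+1)^w\le2^{4\eps\sigma_j/A}$ price vectors of norm at most $w$.

For each such vector and each $\theta$, consider the following subsets of $B^+$. The first are the sets $E_a=\{b:(a,b)\in E(y,\theta)\}$, for $a\in B^+$. The last is the set of \emph{heavy} elements $a$, meaning those with $|E_a|>\eps u/2$. This whole family of sets is determined before the samples are drawn.

A set of size at most $\eps u/2$ has, in expectation, at most $\eps\sigma_j/16$ members in $S_j\setminus\{o\}$. By a Chernoff bound, it has $\eps\sigma_j/2$ or more with probability at most $2^{-\eps\sigma_j/2}$. The family contains at most $2(n+1)2^{4\eps\sigma_j/A}$ sets. So w.h.p.\ each of its sets of size at most $\eps u/2$ has fewer than $\eps\sigma_j$ members in $S_j$.

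Now let $|E(y,\theta)|<\delta u^2$. Then fewer than $\eps u/2$ elements are heavy. So a set $X$ as in \eqref{eq:claim} contains an element $a$ that is not heavy. Then $Y\subseteq E_a\cap S_j$ has fewer than $\eps\sigma_j$ members. This proves \eqref{eq:claim}.

\emph{Without obstacles, the machine grows.} We may now assume \eqref{eq:sample} and \eqref{eq:claim}, and also that $|E(y,\theta)|<\delta u^2$ for every call and both thresholds. We show by induction that
\[
|U_j\cap I|\ge\alpha\sigma_j/2\qquad\text{for all }j<\lambda.
\]
This holds for $j=0$, since $\alpha\sigma_0\le1$.

Consider the call to \Attach\ in iteration $j\le\lambda$, with price vector $y$. The set $U_{j-1}\cap I$ lies in $S_j$ and has at least $\alpha\sigma_{j-1}/2\ge\alpha\sigma_j/4\ge\eps\sigma_j$ members. Let $x\in(S_j\cap I)\setminus W_j$. By Lemma~\ref{lem:paths}, either $d'_y(a,x)>4r$ for all hubs $a$, or $d'_y(x,a)>4r$ for all hubs $a$. By \eqref{eq:inner} and \eqref{eq:claim}, each alternative holds for fewer than $\eps\sigma_j$ such terminals $x$. Thus
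\begin{equation}\label{eq:attached}
|(S_j\cap I)\setminus W_j|<2\eps\sigma_j.
\end{equation}
Next consider a call to \Match\ at level $j$. By Lemma~\ref{lem:paths} and \eqref{eq:outer}, each unmatched source and each unmatched sink form a pair in $E(y,r_{i+1})$. There are equally many of each. By \eqref{eq:claim}, there are fewer than $\eps\sigma_j$. For $j<\lambda$, Lemma~\ref{lem:rebuild} now gives
\[
|U_j\cap I|\ge\alpha\sigma_j-(2+6\mu\Delta)\eps\sigma_j\ge\alpha\sigma_j/2.
\]
This completes the induction. In particular, the cell reaches item 3.

There, a terminal of $W_\lambda$ stays active only if its partner is in $W^*$ and one of their two walks is missing. By Lemma~\ref{lem:connect}, this affects at most $4\mu\Delta\eps\sigma_\lambda$ terminals. We have $I\subseteq S_\lambda$. So by \eqref{eq:attached} and \eqref{eq:sample}, the number of members of $I$ that stay active is at most
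\[
(2+4\mu\Delta)\eps\sigma_\lambda\le\alpha\sigma_\lambda/2\le|I|/2.
\]
At least a quarter of $B$ becomes inactive, which is a success.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A terminal has $3q$ counters, and each can be multiplied by $1-\delta$ or less at most $2\lambda/\delta$ times. So the terminal is inactive after $6q\lambda/\delta+1$ successes. By Lemma~\ref{lem:progress} and the choice of $J$, w.h.p.\ no terminal is active at the end of an epoch. Every request has then been served or has had a terminal dropped. By Lemma~\ref{lem:loss}, an epoch at least halves the expected number of unserved requests. After $O(\lambda)$ epochs, w.h.p.\ none is left.

The round trips of one step come from the calls $\Connect(W^*;r_{i+1},\Gamma_0)$ in disjoint cells. By Lemma~\ref{lem:connect}, their dilation is at most $2\mu\Delta r_q\le hF$. Their congestion over all steps of all epochs is $O(\lambda Q\cdot\mu\Delta\Gamma_0\lambda)\le cF$. The machine gives each served terminal its walk. The terminal sends one packet along it to inform the vertices on the way.

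Every machine is a single vertex, or comes from Lemma~\ref{lem:rebuild} with $L\le r_q$ and $\Gamma=\Gamma_1$. All ears in use at one time have dilation at most $r_q$ and congestion $O(\Gamma_2\lambda)$. So a single small bound covers the running time of every call. A cell makes $O(\mu\lambda)$ calls in each of the $O(\lambda Q)$ steps. The total number of rounds is therefore small.
\end{proof}

\section{From Parallel and Two-Way to One-Way}\label{sec:transform}

\begin{proof}[Proof of Theorem~\ref{thm:twoway}]
Name each link by the identifier of its tail and its port number there. The tail sends this name across the link, so each link becomes a request. Each link together with its return walk is a round trip, and these have congestion and dilation at most $\rho+1$. Apply Theorem~\ref{thm:main} once. Then apply Fact~\ref{fact:delay} in each simulated round.
\end{proof}

\paragraph{Input and Output.}
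For Theorem~\ref{thm:pram}, each end of each link holds an input record of $O(1)$ words and must receive an output record. Records carry the name of the link and the identifier of the node. The PRAM gets them in an array, in arbitrary order. It can convert them to and from adjacency lists by sorting, which takes polylogarithmic time.

\paragraph{Mixing Time.}
In an Eulerian network, each node $v$ has $\deg(v)$ incoming and $\deg(v)$ outgoing links. The lazy random walk stays put with probability $1/2$, and otherwise follows a uniform outgoing link. Following~\cite{GKS,GL}, $\tmix$ is the least $t$ such that, from any starting node, the walk is at each $v$ after $t$ steps with probability $(1\pm1/n)\deg(v)/m$.

\begin{proof}[Proof of Theorem~\ref{thm:pram}]
(a) The identity permutation shows that $\rho(G)\le R$. Also, $G$ has diameter $O(R)$. By Theorem~\ref{thm:twoway}, we can build an undirected breadth-first tree, and use it to count and number the links, in $R^{O(1)}F$ rounds.

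Place a hypercube on the links, with one or two cube nodes per link, hosted at its tail. Each cube edge with distinct hosts is a request, and both hosts know its name. One dimension of the cube induces a multigraph of degree at most two on the links. This is a union of three matchings. View a matching as a permutation that swaps its pairs. For a pair $e,f$, the link $e$, the walk from $e$ to $f$, the link $f$ and the walk from $f$ to $e$ form a round trip.

So the requests have round trips with congestion $O(R\log n)$ and dilation $2R+2$. Apply Theorem~\ref{thm:main}. By Fact~\ref{fact:delay}, each round of the cube then costs $RF$ rounds. By Fact~\ref{fact:cube}, each PRAM step costs $MRF$ rounds. Records move between the two ends of a link by Theorem~\ref{thm:twoway}.

(b) As in~\cite{GKS}, we embed a random graph, but we use its walks only in the forward direction. Create one virtual node for each end of each link, so that $v$ hosts $2\deg(v)$ of them. Let $\Delta$ be as in Lemma~\ref{lem:pair} for $2m$ elements. Each virtual node starts $\Delta$ named lazy random walks of $O(\tmix)$ steps. A walk ends at a uniform virtual node of its last host. W.h.p., these ends can be coupled with independent uniform ones.

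The starting points are distributed in proportion to the stationary distribution. So w.h.p.\ each link carries $O(\Delta)$ walks in each step. Nodes remember the next link of each walk. We obtain a one-way network $G^*$ on the virtual nodes, one round of which costs $O(\tmix\Delta)$ rounds of $G$.

By Lemma~\ref{lem:pair}, w.h.p.\ $G^*$ contains link-disjoint walks of length at most $\Delta$ for the directed edges of a hypercube placed on its nodes. Also w.h.p., all its degrees are $O(\Delta)$. So the walks demanded by a permutation of its links split into $O(\Delta)$ partial permutations of the cube nodes. By Fact~\ref{fact:cube}, $R(G^*)=O(\Delta\log n)\le F$. Now apply part (a) to $G^*$.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
To deliver packets, the PRAM sorts them by destination and writes the $j$th packet for $v$ into the record of the $j$th link of $v$. Minimum spanning trees are found by Bor\r{u}vka's algorithm. Approximate shortest paths and transshipment are computed in~\cite{Li,ASZ}, and approximate maximum flow in~\cite{AKL}. All these algorithms use $m\cdot\poly(\log n)$ work and $\poly(\log n)$ time. Apply Theorem~\ref{thm:pram} with $M$ and $T$ polylogarithmic.
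\end{proof}

\section{Conclusion and Open Problems}

A one-way network that has round trips of congestion and dilation $n^{o(1)}$ can find such round trips in $n^{o(1)}$ rounds. As a result, algorithms designed for two-way networks or for shared memory carry over to one-way networks. After a setup phase, their communication is simulated within a subpolynomial factor of optimal packet forwarding.

Three questions remain. First, our setup time is polynomial in $c+h$, and we have not tried to optimize the exponent. Can it be linear? Second, our benchmark is packet forwarding with known topology, and we have not compared against protocols that use network coding. Third, can the factor $n^{o(1)}$ be made polylogarithmic? Ghaffari and Li~\cite{GL} asked this for undirected random graphs, and our results leave their question open.

\appendix

\section{The Cut-Matching Game}\label{app:mix}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
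We follow~\cite{KRV,Louis}. Let $k=|W|$. After some rounds, let $x_v\in\mathbb R^W$ be the vector whose entry $a$ is the probability that the lazy walk from $a$ is at $v$, minus $1/k$. Then $\sum_vx_v=0$. Put $\Psi=\sum_v\|x_v\|^2$, which is initially less than $k$. A round with permutation $\pi$ replaces $x_v$ by $(x_v+x_{\pi^{-1}(v)})/2$. This lowers $\Psi$ by $\frac14\sum_v\|x_v-x_{\pi(v)}\|^2$.

In each round, the machine draws a uniform $s\in\{-1,1\}^W$ and computes $m_v=\langle x_v,s\rangle$ for all $v$. It does so by applying the earlier averaging steps to $s$ and subtracting the mean. It names as $X$ and $Y$ the elements with the $\lfloor k/2\rfloor$ smallest and the $\lfloor k/2\rfloor$ largest values. Let $m^*$ be a median. The permutation $\pi$ exchanges $X$ and $Y$, and $\sum_vm_v=0$. Hence
\[
\sum_v(m_v-m_{\pi(v)})^2\ge\sum_v(m_v-m^*)^2\ge\sum_vm_v^2.
\]
The last sum has expectation $\Psi$ and is always at most $k\Psi$. By Hoeffding's inequality, with probability at least $1-n^{-3}$, all pairs $v,w$ satisfy $(m_v-m_w)^2\le12\lambda\|x_v-x_w\|^2$. So a round lowers $\Psi$ by at least $\Psi/(96\lambda)$ in expectation, however $\pi$ is chosen.

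After $A\lambda^2$ rounds, Markov's inequality gives $\Psi\le n^{-\Omega(A)}$ w.h.p. The total variation distance from any starting point is at most $\sqrt{k\Psi}$.
\end{proof}

\section{Return Paths Are Necessary}\label{app:lower}

\begin{proposition}
There are strongly connected one-way networks of constant diameter in which certain packets can be delivered in one round if the topology is known, but need $\Omega(n/\log n)$ rounds otherwise. This holds for every algorithm that succeeds with probability at least $1/2$, even if it uses coding.
\end{proposition}

\begin{proof}
A node $s$ has links to $t_1,\dots,t_k$, assigned to its ports in uniformly random order. Each $t_i$ has a link to a node $v$, and $v$ has a link to $s$. Let words have $b=\Theta(\log k)$ bits, with $b\ge2\log_2k$. The node $s$ holds an independent uniform word $x_i$ for each $t_i$. If it knows the order, one round suffices.

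Consider an algorithm with $T\ge1$ rounds and fix its random bits. A link has at most $2^{2bT}$ possible transcripts, silence included. The output of $t_i$ depends only on $i$ and on the transcript of its incoming link. Call a transcript \emph{right for $i$} if it makes $t_i$ output $x_i$. The probability over the words that some transcript is right for $8T$ or more indices is at most $2^{2bT}k^{8T}2^{-8bT}\le2^{-2bT}$.

Suppose that this does not happen. What $s$ sends on each port is determined by the words and the transcript of $(v,s)$. For each such transcript, at most $(8T)^k$ orders make all outputs correct. The success probability is therefore at most
\[
2^{-2bT}+2^{2bT}\,\frac{(8T)^k}{k!}\le2^{-2bT}+2^{2bT}\Big(\frac{8eT}k\Big)^k.
\]
This is $o(1)$ for $T\le k/(100b)$.
\end{proof}

\end{document}
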